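\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\qP}{\mathbf{P}}
\newcommand{\qE}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\interior}{\operatorname{int}}

\begin{document}

\title{The Fluctuations of Convex Hull Peeling}
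\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the scaling limit of the fluctuations of the convex peeling of a Poisson cloud in every dimension, for as long as the limit shape is smooth. The centered height function converges, as a distribution, to the solution of the linearized limit equation driven by white noise. At a fixed point, the height is asymptotically normal with logarithmic variance in dimension three, and its fluctuations stay bounded in higher dimensions. The proof recasts peeling as a martingale control problem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Convex hull peeling ranks a data set by deleting the vertices of its convex hull again and again. Barnett \cite{Barnett} proposed it as a multivariate substitute for order statistics. Dalal \cite{Dalal} showed that $m$ random points in a ball of $\R^d$ have order $m^{2/(d+1)}$ layers. Calder and Smart \cite{CS} proved the law of large numbers: the layers follow a weighted affine normal flow. They asked for the scaling limit of the fluctuations around this flow \cite[Problem 1.5]{CS}.

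Fluctuations are understood for the outermost layers. Calka and Quilan \cite{CQ1,CQ2} proved central limit theorems for a layer of fixed index in a ball or a simple polytope. Marynych and Sadok \cite{MS} found limit laws for the first layers of related set-valued peelings. These results use that a fixed layer depends only on the sample near the boundary. A layer of index comparable to $m^{2/(d+1)}$ depends on a macroscopic part of the sample, through a nonlinear recursion with no known invariant measure.

In this paper we find the limit of the centered fluctuations at these depths, in all dimensions.

\subsection{Main Result}

For $X\subseteq\R^d$, $d\ge2$, the peels and the height function are
\[
K_1=\conv(X),\qquad K_{n+1}=\conv(X\cap\interior K_n),\qquad h_X=\sum_{n\ge1}1_{\interior K_n}.
\]
Let $U$ be a bounded open convex set with smooth boundary, let $f\in C^\infty(\bar U)$ be positive, and let $X_m$ be a Poisson process of intensity $mf$. By \cite[Theorem 1.2]{CS}, $m^{-2/(d+1)}h_{X_m}\to\alpha h$ uniformly, where $\alpha=\alpha(d)>0$ and $h$ is the viscosity solution of
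\begin{equation}\label{e.pde}
\langle Dh,\cof(-D^2h)Dh\rangle=f^2\quad\text{in }U,\qquad h=0\quad\text{on }\partial U.
\end{equation}

Call $T>0$ a \emph{smooth time} if $h$ is $C^\infty$ on $\{h\le T'\}\subseteq\bar U$ for some $T'\in(T,\max h)$. The equation then forces $Dh\ne0$ there, and the level sets have positive curvature. If $f$ is constant and $\partial U$ has positive curvature, then every $T<\max h$ is a smooth time, by Andrews \cite{Andrews}.

For smooth $\dot f$, let $H=\RR\dot f$ solve the linearization of \eqref{e.pde},
\begin{equation}\label{e.lin}
\tfrac{d}{d\ep}\big|_{\ep=0}\big\langle D(h+\ep H),\cof(-D^2(h+\ep H))D(h+\ep H)\big\rangle=2f\dot f
\end{equation}
in $\{h\le T\}$, with $H=0$ on $\partial U$. This is a uniformly parabolic initial value problem in which $h$ plays the role of time. Let $\RR^*$ be the adjoint of $\RR$ with respect to Lebesgue measure.

\begin{theorem}\label{t.main}
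There is a constant $\gamma\ge1$, depending only on $d$, with the following properties. Let $T$ be a smooth time and $\varphi\in C^\infty(\bar U)$.
\begin{enumerate}
\item If $\varphi$ is supported in $\{h<T\}$, then
\[
m^{\frac12-\frac2{d+1}}\int\varphi\,(h_{X_m}-\E h_{X_m})\,dx\ \Longrightarrow\ \mathcal N\Big(0,\ \alpha^2\gamma^2\int f\,(\RR^*\varphi)^2dx\Big).
\]
\item If $0<t\le T$ and $N=\lfloor\alpha m^{2/(d+1)}t\rfloor$, then
\[
m^{\frac12}\Big(\int_{K_N}\varphi\,dx-\E\int_{K_N}\varphi\,dx\Big)\ \Longrightarrow\ \mathcal N\Big(0,\ \gamma^2\int fq^2\,dx\Big),
\]
where $q$ is defined by $\int q\dot f\,dx=\int_{\{h=t\}}\varphi\,(\RR\dot f)\,|Dh|^{-1}dS$.
\end{enumerate}
In both cases the variances converge as well.
\end{theorem}

In other words, the limit of $\sqrt m\,m^{-2/(d+1)}(h_{X_m}-\E h_{X_m})$ is $\alpha\gamma H$, where $H$ solves \eqref{e.lin} with $\dot f=\sqrt f\,\xi$ and $\xi$ is white noise. If the sample acted only through its empirical density, one would predict this with $\gamma=1$. All the microscopic geometry of the peeling is absorbed in the one factor $\gamma$.

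For $d\ge3$ the limit is not a function, and point values have a different scale.

\begin{theorem}\label{t.point}
Let $T$ be a smooth time, let $0<h(x)<T$, and let $N_m$ be a median of $h_{X_m}(x)$. If $d=3$, then
\[
\frac{h_{X_m}(x)-N_m}{\sqrt{\log m}}\ \Longrightarrow\ \mathcal N\Big(0,\frac{\alpha^2\gamma^2}{16\pi}\Big).
\]
If $d\ge4$, then $h_{X_m}(x)-N_m$ is tight.
\end{theorem}

Thus for $d\ge4$ the depth of a point, which is of order $m^{2/(d+1)}$, is determined up to a bounded number of layers. For $d=3$ the limiting variance does not depend on $x$, $f$ or $U$.

\begin{example}
Let $f=1$ on the unit ball. Then $\{h\ge t\}$ is the ball of radius $r$, where $r^{2d/(d+1)}=1-\frac{2d}{d+1}t$. The volume of $K_N$ is asymptotically normal, and
\[
m\Var|K_N|\to\frac{4d|B_1|\gamma^2}{(d+1)^2}\;r^{\frac{2d(d-1)}{d+1}}\int_r^1s^{-\frac{(d-1)^2}{d+1}}\,ds .
\]
\end{example}

We note three limitations. We center at the mean or the median, and we do not expand these to the precision of the fluctuations. We stop before any singularity of $h$, and in particular before its maximum. We do not compute $\alpha$ or $\gamma$.

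\subsection{Control interpretation and overview of proof}

The game used in \cite{CS} has two players. We remove one of them by changing the coupling. Given a peel, the points inside it are a fresh Poisson process, so they can be generated by their heights above that peel. Each layer is then a convex envelope, and a convex envelope is an infimum over martingales; compare Oberman \cite{Oberman}. The $n$th layer becomes the value of an $n$-step control problem. The optimal strategy is a random walk that runs backward through the layers, and the derivative of a layer with respect to a Poisson point is the probability that the walk visits the point.

By the Poincar\'e inequality, it is then enough to show that these probabilities are, to leading order, a deterministic kernel times a local random factor. This scheme is familiar in linear homogenization; see Gloria and Otto \cite{GO} and Gu and Mourrat \cite{GM}. Here the walk is determined by the solution itself and is not elliptic. We need four ingredients.

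First, the layers are close to paraboloids down to scale one. We combine perturbed test functions (Evans \cite{Evans}) with an improvement of flatness in the manner of Savin \cite{Savin}. The only quantitative input is the cell estimate of \cite{CS}.

Second, the walk satisfies a local limit theorem down to a random scale with good moments. For linear uniformly elliptic equations, estimates of this kind are due to Armstrong, Fehrman and Lin \cite{AFL}.

Third, nearby walks can merge. Irreducibility is the usual difficulty for non-elliptic balanced walks; see Berger and Deuschel \cite{BD}. We plant a stack of cheap points which all nearby walks must use with positive probability. This is a finite energy argument, as in Burton and Keane \cite{BK}.

Fourth, the walk forgets the distant past. It is nearly optimal for the problem restarted from a paraboloid, and we show that it therefore agrees with the walk of that problem at most steps. This is a form of the asymptotic essential uniqueness of Aldous \cite{Aldous}.

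\subsection{Outline}

Section \ref{s.control} sets up the control problem. Section \ref{s.flat} proves flatness. Section \ref{s.walk} studies the walk. Section \ref{s.fluct} compares the peeling with a sum of independent cell problems and proves the theorems.

\section{The Control Problem}\label{s.control}

Constants $C$ and $c$ may depend on $d,U,f,T$, and $m$ is large. We write
\[
k=d-1,\qquad L=m^{1/(d+1)},\qquad\rho=1/\alpha,\qquad\nu=\rho/(d+1),
\]
and we fix $\beta=1/100$, $\ep=1/(10k)$ and $\ep_1=\ep/40$.

\subsection{The cell problem}

Let $\Pi_1,\Pi_2,\dots$ be independent unit Poisson processes on $\R^k\times(0,\infty)$. The \emph{cell solution} started at time $j$ from a strictly convex quadratic polynomial $v_j$ is defined by letting $v_n$ be the largest convex function such that
\[
v_n(y)\le v_{n-1}(y)+e\qquad\text{for all }(y,e)\in\Pi_n .
\]
Given the earlier peels of a Poisson cloud, the points inside the current peel form a Poisson process. This is the spatial Markov property; see Last and Molchanov \cite{LM}. The map $(y,e)\mapsto(y,v_{n-1}(y)+e)$ preserves volume. Hence the epigraphs of the $v_n$ have the law of the peels of a unit cloud in the epigraph of $v_j$.

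The functions $v_n$ increase with $n$. They decrease when points are added or lowered. Adding an affine function to a cell solution gives a cell solution. Almost surely, each $v_n$ with $n>j$ is piecewise affine on a triangulation whose vertices come from $\Pi_n$.

The \emph{walk} from $(x,n)$ starts at $Y_n=x$. Given $Y_i$, it moves to a vertex $Y_{i-1}$ of the facet of $v_i$ above $Y_i$, chosen with the barycentric weights of $Y_i$. Let $e_i$ be the height of the corresponding point of $\Pi_i$. We write $\qP$ and $\qE$ for the law of the walk given the noise. The walk is a martingale, and for $j\le l\le n$,
\begin{equation}\label{e.control}
v_n(x)=\qE\Big[v_l(Y_l)+\sum_{l<i\le n}e_i\Big].
\end{equation}
By Jensen's inequality, \eqref{e.control} holds with $\le$ for every martingale from $x$ whose $i$th step lands on a point of $\Pi_i$.

\begin{theorem}[Calder and Smart {\cite[Theorem 2.12]{CS}}]\label{t.CS}
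Consider a unit cloud in the epigraph of $\frac12|x|^2$, and let $r\ge t\ge1$. With probability at least $1-C\exp(-ct^{2/3})$, every point $(x,\frac12|x|^2+r)$ with $|x|<r$ has height within $(\log r)^3r^{1/2}t$ of $\alpha r$.
\end{theorem}

For a symmetric matrix $B$ with $|B|\le\frac12$, put
\[
\rho_B=\rho\det(I+B)^{1/(d+1)}=\rho+\nu\tr B+O(|B|^2).
\]
Let $v$ start at time $0$ from $\frac12x\cdot(I+B)x$. After a volume preserving affine map, Theorem \ref{t.CS} with $t=s^{1/7}$ gives, for every $x_0$,
\begin{equation}\label{e.cell}
\P\Big[\sup_{|x-x_0|\le1,\ n\le s}|v_n(x)-v_0(x)-\rho_Bn|>s^{2/3}\Big]\le Ce^{-s^c}.
\end{equation}
By the \emph{cell model} we mean the case $B=0$.

\subsection{Gauge functions}

Put the origin in $\{h>T'\}$ and fix $T_1\in(T,T')$. Let $G(\cdot,t)$ be the gauge of $\{h\ge t\}$, that is, the convex $1$-homogeneous function equal to $1$ on its boundary. For $\theta\in S^k$, let $A$ be the Hessian of $G$ restricted to $\theta^\perp$, and let $J(\theta,g)=g^{d+1}/f(\theta/g)$. The level sets of $h$ move with speed $(\kappa/f^2)^{1/(d+1)}$, where $\kappa$ is the Gauss curvature. Since $\kappa=G^{d+1}|DG|^{-d-1}\det A$ and the speed is $G_t/(G|DG|)$, this reads
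\begin{equation}\label{e.G}
G_t=J(\theta,G)^{2/(d+1)}(\det A)^{1/(d+1)} .
\end{equation}
Its linearization, acting on $1$-homogeneous functions $P$, is
\begin{equation}\label{e.L}
P_t=\mathcal LP:=\frac{G_t}{d+1}\Big(\tr\big(A^{-1}D^2P|_{\theta^\perp}\big)+2\frac{J_g}{J}P\Big).
\end{equation}
We extend $f$ smoothly a little outside $U$, and $G$ smoothly to small negative times. Layer $n$ corresponds to the time $t_n=\rho n/L^2$.

Now let the $\Pi_n$ be independent Poisson processes on $S^k\times(0,\infty)$ of intensity $L^kd\theta\,de$. Define $\Phi$ by
\[
\partial_e\Phi=L^{-2}J(\theta,\Phi),\qquad\Phi(\theta,g,0)=g,
\]
with $\Phi=\infty$ after blow-up. For any gauge $g$ of a body in $\bar U$, the points $\theta/\Phi(\theta,g(\theta),e)$ form a Poisson process of intensity $mf$ in that body. Put $g_0=G(\cdot,0)$, and let $g_n$ be the largest convex $1$-homogeneous function such that
\[
g_n\le G(\cdot,T_1)\qquad\text{and}\qquad g_n(\theta)\le\Phi(\theta,g_{n-1}(\theta),e)\quad\text{for all }(\theta,e)\in\Pi_n .
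\]
This is the \emph{gauge model}, and $\{h\ge T_1\}$ is its \emph{core}. By the Markov property, we may couple it with $X_m$ so that $g_n$ is the gauge of $K_n$ until the layers first touch the core. We only consider $n\le\alpha L^2T$. Distances on $S^k$ are multiplied by $L$.

\subsection{Charts}

Fix a center $(\theta_0,n_0)$, and evaluate $G$, $J$, $A$ at $(\theta_0,t_{n_0})$. Choose a linear map $\mathsf M:\R^k\to\theta_0^\perp$ with $\mathsf M\mathsf M^{t}=G_tA^{-1}$. By \eqref{e.G}, its determinant has absolute value $\omega:=J/G_t$. Put $z(x)=\theta_0+\mathsf Mx/L$ and
\[
v_n(x)=L^2G_t^{-1}\big(g_n(z(x))-DG\cdot z(x)\big).
\]
Use $x$ as the coordinate of the direction of $z(x)$, and multiply the heights $e$ by $\omega|z|^{-d}$. The noise over the hemisphere around $\theta_0$ then becomes a unit Poisson process on $\R^k\times(0,\infty)$.

In this chart the $v_n$ are convex and satisfy $v_n(y)\le\Phi(y,v_{n-1}(y),e)$ for all $(y,e)\in\Pi_n$. Equality holds for some such point at each extreme point of the graph that is not on the core. The transformed map $\Phi$ is nondecreasing in $v$ and $e$, and
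\begin{equation}\label{e.step}
\Phi(y,v,e)=v+e\Big(1+O\Big(\frac{|y|}L+\frac{|v|+e}{L^2}\Big)\Big)
\end{equation}
when the error term is small. The function $G(\cdot,t_n)$ becomes $\frac12|x|^2+\rho(n-n_0)$ plus a smooth remainder of size $O((|x|+|n-n_0|^{1/2})^3/L)$. We write
\[
u_n(x)=v_n(x)-\tfrac12|x|^2-\rho(n-n_0).
\]
The walk is defined from the facets of $v_n$ as before.

We use only centers with $\theta_0$ in a fixed $1$-net of the sphere and $0\le n_0\le\alpha L^2T_1$ an integer. We regard the cell model as a chart with $L=\infty$ and $n_0=0$. Conditions involving $L$ are void in that case.

\subsection{Good points}

\begin{definition}
A lattice point $(x,n)$ of a chart is \emph{good at scale $\ell$} if the following holds for each $j\in[n-\ell^2,n]$, $j\ge0$, and each symmetric $B$ with $|B|\le\frac12$ and entries in $\ell^{-3}\Z$. The cell solution driven by the noise of the chart and started at time $j$ from $\frac12y\cdot(I+B)y$ is within $\ell^{3/2}$ of $\frac12y\cdot(I+B)y+\rho_B(i-j)$ for $|y-x|\le2\ell+k$ and $j\le i\le n$. Any other point is good if a nearest lattice point is.
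\end{definition}

By \eqref{e.cell}, a point fails to be good at scale $\ell$ with probability at most $Ce^{-\ell^c}$. Let $\Omega$ be the event that, in every chart, all points with $|x|\le L$ and $n\le\alpha L^2T$ are good at all integer scales in $[L^{\ep_1/4},L]$. Then
\[
\P[\Omega^c]\le Ce^{-L^c}.
\]
In the cell model, $\Omega$ is the sure event.

The event $\Omega$ consists of two-sided bounds on monotone functions of the noise. So if it holds both with and without an additional point, it also holds when that point is raised to any greater height.

\section{Flatness}\label{s.flat}

\subsection{Comparison}

We first show that $v$ is an approximate viscosity solution of $v_t=\rho\det(D^2v)^{1/(d+1)}$.

\begin{lemma}\label{l.touch}
Let $(x_0,n)$ be good at scale $\ell$. Let $Q=\bar B_\ell(x_0)\times\{n-s,\dots,n\}$ with $1\le s\le\min\{n,\ell^2\}$, and let $\ell^{-1/2}\le\eta\le c$. Let $\psi$ be smooth, with $D^2\psi(x_0,n)=I+B$ and $|B|\le\frac14$. Suppose that on $Q$ the function $\psi$ is within $\eta\ell^2$ of its parabolic Taylor polynomial of order two at $(x_0,n)$, and that $|y|/L+(|\psi|+\ell^2)/L^2\le\eta$.
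\begin{enumerate}
\item Suppose $v\ge\psi$ on $Q$, with equality at $(x_0,n)$, and $\psi+\ell^2$ lies below the core. If $s<\ell^2$, suppose also that $v\ge\psi+\ell^2$ at time $n-s$. Then $\psi_t(x_0,n)\ge\rho_B-C\eta$.
\item Suppose $v\le\psi$ on $Q$, with equality at $(x_0,n)$. If $s<\ell^2$, suppose also that $v\le\psi-\ell^2$ at time $n-s$. Then $\psi_t(x_0,n)\le\rho_B+C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1). Let $C_1$ be large and let $B'$ be $B-C_1\eta I$, rounded to the grid. If the conclusion fails with a large enough constant, then $\rho_{B'}\ge\psi_t(x_0,n)+C_1\eta$. Let $a(x)$ be the tangent affine function of $\psi(\cdot,n)$ at $x_0$, and put
\[
p(x,t)=a(x)+\tfrac12(x-x_0)\cdot(I+B')(x-x_0)+\rho_{B'}(t-n).
\]
The hypotheses give $v\ge p+(\frac12C_1-2)\eta\ell^2$ on the bottom and the lateral boundary of $Q$. Since the point is good, there is a cell solution $v'$, started at time $n-s$, with $|v'-p|\le\ell^{3/2}\le\eta\ell^2$ on $Q$. Define
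\[
b=a+(1-C\eta)(v'-a)+\tfrac14C_1\eta\ell^2 .
\]
We have $|v'-a|\le C\ell^2$ on $Q$, with $C$ independent of $C_1$. So for large $C_1$, we have $b\le v$ on the bottom and the lateral boundary, while $b>v$ at $(x_0,n)$. By \eqref{e.step}, for $(y,e)\in\Pi_t$ with $y\in B_\ell(x_0)$,
\[
b_t(y)\le b_{t-1}(y)+(1-C\eta)\min\{e,C\ell^2\}\le\Phi(y,b_{t-1}(y),e).
\]

Consider the first $t$ for which $v_t-b_t$ has a negative minimum on the ball. Let $y$ be an extreme point of the set of minimizers. Since $b_t$ is convex, $v_t$ is not affine on any segment having $y$ in its relative interior. So $y$ gives an extreme point of the graph of $v_t$, and this point is below the core. For some $(y,e)\in\Pi_t$ we get
\[
v_t(y)=\Phi(y,v_{t-1}(y),e)\ge\Phi(y,b_{t-1}(y),e)\ge b_t(y),
\]
a contradiction.

For (2), reverse the signs. The extreme point is now a vertex of $b_t$, where $b_t(y)=b_{t-1}(y)+(1+C\eta)e\ge\Phi(y,v_{t-1}(y),e)\ge v_t(y)$.
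\end{proof}

\begin{lemma}\label{l.global}
On $\Omega$, if $L^{\ep_1}\le N\le\alpha L^2T$, then $|g_n-G(\cdot,t_n)|\le CN^{0.9}L^{-2}$ on $S^k$ for all $n\le N$. In particular, the layers do not touch the core.
\end{lemma}

\begin{proof}
Let $\ell=\lceil N^{1/4}\rceil$ and $\delta=N^{-1/10}$. Define $s_n(\theta)\in[0,\alpha L^2T_1]$ by $g_n(\theta)=G(\theta,t_{s_n(\theta)})$. Let $\Lambda$ be the maximum of $s_n(\theta)-(1+\delta)n$ over $\theta$ and $n\le N$, attained at $(\theta,n)$. Suppose $\Lambda>C_1\ell^2$, with $C_1$ large.

The barrier $G(\cdot,t_{(1+\delta)j+\Lambda})$ lies above $g_j$ for $j\le n$ and touches it at $(\theta,n)$. Work in the chart centered nearest to $(\theta,s_n(\theta))$. There the barrier exceeds $v_0$ by at least $\ell^2$ if $n<\ell^2$. At the touching point it has Hessian $I+O(1/L)$ and time derivative $(1+\delta)\rho+O(1/L)$. Lemma \ref{l.touch}(2), with $\eta=C\ell^{-1/2}$, gives $\delta\le CN^{-1/8}$, which is false.

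Thus $s_n\le n+\delta N+C_1\ell^2$. The lower bound follows in the same way from Lemma \ref{l.touch}(1), applied at the minimum of $s_n(\theta)-(1-\delta)n$.
\end{proof}

\subsection{Improvement of flatness}

Let $Q_r(x,n)$ be the set of $(y,j)$ with $|y-x|\le r$ and $\max\{0,n-r^2\}\le j\le n$.

\begin{definition}
A point $(x,n)$ is \emph{flat at scale $r$} if there is an affine function $a(y)$ such that $|u_j(y)-a(y)|\le r^{2-\beta}$ on $Q_r(x,n)$.
\end{definition}

\begin{lemma}\label{l.improve}
There is a $\vartheta\in(0,1)$ such that the following holds for large $R$. Suppose $n\ge R^2$, the point $(x,n)$ is flat at scale $R$, and all points of $Q_R(x,n)$ are good at scale $\ell=\lceil\sqrt R\rceil$. Suppose also that on $Q_R(x,n)$ we have $|y|/L+(|v|+R^2)/L^2\le R^{-1/20}$ and $v+R^2$ lies below the core. Then $(x,n)$ is flat at scale $\vartheta R$.
\end{lemma}

\begin{proof}
Subtract the affine function from $u$, so that $|u|\le R^{2-\beta}$ on $Q_R$. We use Lemma \ref{l.touch} with $\eta=CR^{-1/20}$. Test functions for $u$ are turned into test functions for $v$ by adding back what was subtracted.

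Step 1. We find constants $K$ and $c_1>0$ with the following property. Fix $\delta>0$ and let $R$ be large depending on $\delta$. If $r\ge\delta R$, $M\in[\delta,2]R^{2-\beta}$, and $Q_{Kr}\subseteq Q_R$ is a cylinder on which $\osc u\le M$, then $\osc u\le(1-c_1)M$ on the cylinder $Q_r$ with the same top center.

Normalize so that $0\le u\le M$ on $Q_{Kr}$ and the top center is $(0,2r^2)$. Let $s=\sqrt M/8$. For each $y_0$, the function $u+\frac12|y-y_0|^2$ is convex. Hence $u_0$ varies by at most $M/4$ over distances $s$ in $B_{2r}$. Suppose that $E=\{u_0\ge M/2\}\cap B_r$ has at least half the measure of $B_r$. The other case is symmetric. Mollify $1_E$ at scale $s$ to get $\psi_0$, so that $u_0\ge M\psi_0/4$. For small $\lambda>0$, put
\[
\psi=\lambda M\Big(e^{\nu t\Delta}\psi_0-\frac{4(|y|^2+2k\nu t)}{K^2r^2}\Big)-C_2\lambda^2M^2\Big(\frac1{s^2}-\frac1{s^2+t}\Big)-R^{-3\beta/2}t .
\]
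Then $|D^2\psi|\le C\lambda M/(s^2+t)+O(R^{-\beta})\le\frac14$. The Taylor remainder on cylinders of size $\ell$ is $O(\ell^3/s)$. For large $C_2$, independent of $\lambda$,
\[
\psi_t\le\rho_{D^2\psi}-\rho-\tfrac12R^{-3\beta/2}.
\]
Moreover $\psi\le u$ at $t=0$ and for $|y|\ge Kr/2$. If $u-\psi$ had a minimum below $-\ell^2$ on $\bar B_{Kr}\times[0,2r^2]$, then Lemma \ref{l.touch}(1) would apply at the minimum and contradict the last display. So $u\ge\psi-\ell^2$.

On $Q_r$ we have $e^{\nu t\Delta}\psi_0\ge c$. Choosing $K$ large and then $\lambda$ small gives $u\ge c_1M$ on $Q_r$.

Step 2. Suppose the lemma fails along a sequence $R\to\infty$. Iterating Step 1 any fixed number of times shows that the functions $R^{\beta-2}u(x+Ry,n+R^2t)$ are asymptotically equicontinuous on the cylinder of radius $\frac12$. A subsequence converges uniformly to a continuous $\bar u$ with $|\bar u|\le1$.

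A smooth test function for $\bar u$ rescales to one whose Hessian and time derivative are $O(R^{-\beta})$. Both $\eta$ and the quadratic term in $\rho_B$ are $o(R^{-\beta})$. So Lemma \ref{l.touch} shows that $\bar u$ is a viscosity solution of $\bar u_t=\nu\Delta\bar u$. It is therefore within $C\vartheta^2$ of an affine function of $y$ on the cylinder of radius $\vartheta$. Choosing $\vartheta$ with $C\vartheta^2\le\frac12\vartheta^{2-\beta}$ gives a contradiction.
\end{proof}

\begin{proposition}\label{p.flat}
Let $(x,n)$ be a point of a chart with $|x|+|n-n_0|^{1/2}\le3L^{1/2}$, and let $C\le r\le L^{1/2}$. If $n\ge L^{\ep_1}$, then
\[
\P[\Omega\text{ holds and }(x,n)\text{ is not flat at scale }r]\le Ce^{-r^c}.
\]
If $r\ge L^{\ep_1}$, then $(x,n)$ is flat at scale $r$ on $\Omega$. In the cell model, the probability bound holds for all $x$, $n$ and $r$.
\end{proposition}

\begin{proof}
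Let $N=\max\{n,r^{1/0.47}\}$ and $R_1=N^{0.47}$. Suppose $\vartheta R_1\le R\le R_1$. By Lemma \ref{l.global} and Taylor's formula for $G$, the function $u$ differs from an affine function on $Q_R(x,n)$ by at most
\[
CN^{0.9}+CR^2(R+L^{1/2})/L\le CN^{0.9}+CR^2N^{-0.03}\le R^{2-\beta}.
\]
In the cell model the same bound follows from \eqref{e.cell}, outside an event of probability $Ce^{-N^c}$.

If $N>n$, then $r=R_1$ and we are done. Otherwise, choose $i$ with $\vartheta^{-i}r\in[\vartheta R_1,R_1]$ and apply Lemma \ref{l.improve} $i$ times. The chart errors are at most $CN^{-0.03}\le R_1^{-1/20}$. The goodness needed at scale $R$ fails with probability at most $CR^{k+2}e^{-R^c}$, and it holds on $\Omega$ when $R\ge L^{\ep_1}$. Sum over the scales.
\end{proof}

\section{The Backward Walk}\label{s.walk}

\subsection{Covariance}

For an integer $r\le L^{1/8}$, call $(x,n)$ \emph{$r$-regular} if every lattice point $(y,j)$ with $|y-x|\le r^4$ and $\max\{0,n-r^2\}\le j\le n$ is good at scale $r$ and flat at all integer scales in $[r,r^4]$. Unless a chart has been fixed, we use the chart centered nearest to the point. By Proposition \ref{p.flat}, a point with $n\ge L^\ep$ fails to be $r$-regular on $\Omega$ with probability at most $Ce^{-r^c}$. On $\Omega$, every point is $r$-regular for $r\ge L^{\ep_1}$.

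\begin{lemma}\label{l.block}
Suppose $\Omega$ holds, $(x,n)$ is $r$-regular with $r\ge C$, and $\tau\le\min\{r^2,n\}$. Then the first $\tau$ steps of the walk from $(x,n)$ have length at most $r$ and use points with $e\le r^2$. Moreover, $Z=Y_{n-\tau}-x$ and $\mathsf E=\qE\sum_{n-\tau<i\le n}e_i$ satisfy
\begin{gather}
\mathsf E+\tfrac12\qE|Z|^2=\rho\tau+O(r^{2-\beta}),\label{e.cost}\\
\qE[Z\otimes Z]=2\nu\tau I+O(r^{2-\beta/2}),\qquad\mathsf E=2\nu\tau+O(r^{2-\beta/2}).\label{e.cov}
\end{gather}
\end{lemma}

\begin{proof}
On a segment of length $s$ where $v_j$ is affine, $u_j$ exceeds its chord by $s^2/8$ at the midpoint. So flatness at scale $r$ forces the nearby facets to have diameter at most $4r^{1-\beta/2}$. It also gives $v_j-v_{j-1}\le\rho+2r^{2-\beta}$. This proves the first claim, and $|Z|\le r^3$.

Comparing the affine approximations at dyadic scales, we find an affine $a$ such that $|u_j(y)-a(y)|\le C(r+|y-x|)^{2-\beta}$ wherever the walk can go. By \eqref{e.step} and Lemma \ref{l.global}, the identity \eqref{e.control} holds with each $e_i$ multiplied by $1+O(L^{-1/5})$. Since $\qE Z=0$,
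\[
\big|(1+O(L^{-1/5}))\mathsf E+\tfrac12\qE|Z|^2-\rho\tau\big|\le C(r^2+\qE|Z|^2)^{1-\beta/2}.
\]
Hence $\mathsf E+\qE|Z|^2\le Cr^2$, and \eqref{e.cost} follows.

Now use the walk as a competitor for the cell solution started at time $n-\tau$ from $\frac12y\cdot(I+B)y$. Goodness gives $\rho_B\tau-Cr^{3/2}\le\mathsf E+\frac12\qE[Z\cdot(I+B)Z]$ for all $|B|\le\frac14$. Subtracting \eqref{e.cost},
\[
\tfrac12\qE[Z\cdot BZ]\ge\nu\tau\tr B-Cr^2|B|^2-Cr^{2-\beta}.
\]
Letting $B$ range over $|B|=r^{-\beta/2}$ gives the covariance. The formula for $\mathsf E$ follows because $\rho-k\nu=2\nu$.
\end{proof}

\subsection{Local law}

Let $\K_n$ be the derivative of the map $g_{n-1}\mapsto g_n$. On $\Omega$, in a chart,
\[
(\K_nP)(x)=\qE\big[a_nP(Y_{n-1})\big],\qquad a_n=\partial_g\Phi=J(\theta,\Phi)/J(\theta,g),
\]
where the walk starts at $(x,n)$ and $a_n$ is evaluated at the chosen vertex. In the cell model $a_n=1$. A \emph{flow} is a sequence of finite nonnegative measures $\mu_j$, $j\le N$, with $\mu_{j-1}=\mu_j\K_j$.

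The \emph{limit equation} is \eqref{e.L} in the gauge model and $\psi_n'=\nu\Delta\psi_n$ in the cell model. At the center of a chart, with $n$ as time, \eqref{e.L} reads
\begin{equation}\label{e.Lchart}
\partial_n\psi=\nu\Delta\psi+2\nu L^{-2}G_t(J_g/J)\psi .
\end{equation}

Fix a large constant $r_0$. Let $R_*(z,j)$ be the least integer $r\ge r_0$ such that, for every $D\ge r$, all points $(y,n)$ with $\dist(y,z)\le D$ and $j\le n\le j+D^2$ are $s$-regular for all $s\in[D^{1/40},L^{1/8}]$. Then
\begin{equation}\label{e.Rstar}
\P[\Omega\cap\{R_*(z,j)>r\}]\le Ce^{-r^c}\quad\text{if }j\ge L^\ep,\qquad R_*\le CL^\ep\quad\text{on }\Omega .
\end{equation}
In the cell model the first bound holds for all $j\ge0$.

\begin{lemma}\label{l.local}
Suppose $\Omega$ holds. Let $\mu$ be a flow, let $R_*(z,j)\le r\le cL$, and put
\[
\M=\sup\big\{D^{-k}\mu_N(B_D(z)):D\ge r+\sqrt{N-j}\big\}.
\]
Then $\mu_j(B_r(z))\le C\M r^k$. Moreover, let $\chi=r^{-k}\chi_0((\cdot-z)/r)$ with $\chi_0\in C_c^\infty(B_C)$, and let $\psi$ solve the limit equation with $\psi_j=\chi$. Then
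\[
|\mu_j(\chi)-\mu_N(\psi_N)|\le C_{\chi_0}r^{-c}\M .
\]
\end{lemma}

\begin{proof}
Let $\M^*$ be the supremum of $D^{-k}\mu_i(B_D(z))$ over $D\ge r$ and $j\le i\le\min\{N,j+D^2\}$. It is finite.

Step 1. Take such a pair $(D,i)$, and let $\psi$ start at time $i$ from a bump at scale $D$. On the sphere we may assume $D\le CL$, and we use the constant $L^{-k}$ as the bump if $D\ge cL$. Put $D_n=(D^2+n-i)^{1/2}$. The classical estimates for parabolic equations with smooth coefficients \cite{Friedman} give
\[
|\partial_y^a\partial_n^b\psi_n(y)|\le CD_n^{-k-|a|-2b}\exp(-c\dist(y,z)^2/D_n^2),\qquad|a|+2b\le4 .
\]
Cut $[i,N]$ into consecutive blocks $[n,n+\tau]$, where $\tau=\min\{s^2,N-n\}$ and $s=\lceil D_n^{1/10}\rceil$. We claim that
\begin{equation}\label{e.consist}
|\K_{n+\tau}\cdots\K_{n+1}\psi_n-\psi_{n+\tau}|(y)\le Cs^{2-\beta/2}D_n^{-k-2}\big(1+\dist(y,z)/D_n\big)^{-2k}.
\end{equation}

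Suppose $\dist(y,z)\le D_n^2$. Then $(y,n+\tau)$ is $s$-regular. In its chart, the product of the weights along the walk is
\[
1+L^{-2}\big(G_tJ_g/J+O(L^{-1/5})\big)\sum e_i .
\]
Expand $\psi_n$ to second order in space and first order in time. By \eqref{e.cov} and \eqref{e.Lchart}, the main terms cancel, up to the error in \eqref{e.consist}. Since $|Z|\le s^3$ and $\sum e_i\le s^4$, and $D_n\le CL$, the remaining terms are at most $C(s^7D_n^{-1}+s^2L^{-1/5})D_n^{-k-2}$ times the Gaussian factor. This is smaller still.

Suppose $\dist(y,z)>D_n^2$. Regularity at the scale $\max\{s,\lceil(2\dist(y,z))^{1/40}\rceil\}$ shows that the walk moves by less than $\dist(y,z)/2$, with bounded weights. Both terms in \eqref{e.consist} are then $O(e^{-c\dist(y,z)})$. This proves the claim.

Integrating \eqref{e.consist} against $\mu_{n+\tau}$ gives at most $Cs^{2-\beta/2}D_n^{-2}\M^*$. Summing over the blocks,
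\begin{equation}\label{e.telescope}
|\mu_i(\psi_i)-\mu_N(\psi_N)|\le CD^{-\beta/20}\M^* .
\end{equation}

Step 2. We have $D_N\ge\max\{D,\sqrt{N-j}\}$, so $\mu_N(\psi_N)\le C\M$. Take a nonnegative bump that dominates $D^{-k}1_{B_D(z)}$. Then \eqref{e.telescope} gives $\M^*\le C\M+Cr^{-\beta/20}\M^*$. For large $r_0$ this yields $\M^*\le C\M$. Both claims follow.
\end{proof}

\subsection{Merging}

The local law does not exclude that two walks live forever on disjoint interlaced sets. The next lemma does.

\begin{lemma}\label{l.merge}
For every $\delta>0$ and every sufficiently large integer $R$, there are $S$ and $c_R>0$ such that the following holds in the cell model for each $n\ge S$. With probability at least $1-\delta$, there is a point $y$ such that the walk from $(x,n)$ satisfies $\qP[Y_{n-S}=y]\ge c_R$ for all $x\in[0,R)^k$.
\end{lemma}

\begin{proof}
Fix a small constant $\lambda$ and a large constant $K$. We then choose an integer $\ell$ large, $\kappa$ small and $R$ large, in this order. Let $S=\ell^2+R^2$, and relabel time so that $n-S$ becomes $0$.

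Step 1. A \emph{stack} at $z\in\Z^k\cap[0,R)^k$ is a sequence of points $(y_i,e_i)\in\Pi_i$, $1\le i\le\ell^2$, with $y_i\in z+[0,\kappa)^k$ and $e_i<\kappa$. Form $\Pi'$ by adding to $\Pi$ an independent, uniformly distributed stack. By the Mecke formula, the law of $\Pi'$ has density $\mathcal S/\E\mathcal S$ with respect to the law of $\Pi$, where $\mathcal S$ is the number of stacks. This number is a sum of $R^k$ independent identically distributed variables. So the two laws are within $\delta/2$ in total variation for large $R$, and it suffices to treat $\Pi'$.

Let $z$ be the location of the added stack. With probability at least $1-\delta/2$, the original noise $\Pi$ has three properties:
\begin{itemize}
\item the point $(z,\ell^2)$ is flat at scale $K\ell$;
\item $R_*(z,\ell^2)\le\lambda\ell$;
\item $\Pi_1,\dots,\Pi_{\ell^2}$ have no points in $B_{K\ell}(z)\times(0,\sqrt\kappa)$.
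\end{itemize}
Assume these. Translate $z$ to the origin and subtract an affine function. Then
\[
v_i=\tfrac12|x|^2+\rho i+o(\ell^2)\quad\text{on }B_{K\ell},\qquad0\le i\le\ell^2 .
\]
Primes refer to $\Pi'$. We have $v_0\le v_i'\le v_i$, so $v_i'$ is $C\ell$-Lipschitz on $B_\ell$ for these $i$.

Step 2. We show that the walk for $\Pi'$ reaches the stack. Since
\[
v_i'(y_i)\le v'_{i-1}(y_i)+\kappa\le v'_{i-1}(y_{i-1})+C\kappa\ell,
\]
we have $v'_{\ell^2}(y_{\ell^2})=o(\ell^2)$. Convexity and the bound $v'_{\ell^2}\le C\ell^2$ on $B_\ell$ give $v'_{\ell^2}\le C\lambda\ell^2$ on $B_{\lambda\ell}$. For small $\lambda$, it follows that $v_{\ell^2}-v'_{\ell^2}\ge\rho\ell^2/2$ on that ball.

Apply Lemma \ref{l.local} to the walk for $\Pi$ from $(x,S)$, with $r=\lambda\ell$. Here $\M\le R^{-k}$ and $\mu_N(\psi_N)\ge cR^{-k}$. Hence $\qP[Y_{\ell^2}\in B_{\lambda\ell}]\ge c(\lambda\ell/R)^k$. Using this walk as a competitor for $v'$ down to time $\ell^2$,
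\[
v_S(x)-v'_S(x)\ge c\ell^2(\lambda\ell/R)^k .
\]
Conversely, follow the walk for $\Pi'$. Along steps that use points of $\Pi$, we have $v_i(y)\le v_{i-1}(y)+e$ and $v_i'(y)=v'_{i-1}(y)+e$. At a point of the stack, $v_i-v_i'\le C\ell^2$. At time $0$, $v=v'$. By convexity of $v_i$ and induction,
\[
v_S(x)-v'_S(x)\le C\ell^2\,\qP'[\text{the walk uses a point of the added stack}].
\]
So this probability is at least $c(\lambda\ell/R)^k$.

Step 3. We show that the walk then descends the stack. Suppose $Y_{i-1}=y_i$ with $i\ge2$. As above, $v'_{i-1}(y_i)\le v'_{i-2}(y_i)+C\kappa\ell$. By \eqref{e.control} and Jensen's inequality, the next point used has expected height at most $C\kappa\ell$.

The affine function of the facet above $y_i$ has slope $O(\ell)$ and value $O(\ell^2)$ at $y_i$. For large $K$ it lies strictly below $v_0$ on $\partial B_{K\ell}$, so the facet lies over $B_{K\ell}$. Every available point other than $y_{i-1}$ therefore has height at least $\sqrt\kappa$. For small $\kappa$, the walk moves to $y_{i-1}$ with probability at least $\frac12$. Thus $\qP'[Y_0=y_1]\ge c2^{-\ell^2}(\lambda\ell/R)^k$.
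\end{proof}

\section{Fluctuations}\label{s.fluct}

\subsection{Variance bounds}

We consider two statistics of layer $N\le\alpha L^2T$ in the gauge model. Each comes with a terminal measure $\mu_N$ and an envelope $\M(y,j)$.
\begin{itemize}
\item[(A)] For smooth $\varphi\ge0$, let $F=-m\int_{\{g_N\le1\}}\varphi\,dx$. Put
\[
\mu_N=L^k\varphi(\theta/g_N)g_N^{-d-1}d\theta,\qquad\M=1 .
\]
\item[(B)] For $\bar\theta\in S^k$ and $N\ge cL^2$, let $F=L^2g_N(\bar\theta)$. Put
\[
\mu_N=\delta_{\bar\theta},\qquad\M(y,j)=\big(1+\dist(y,\bar\theta)+\sqrt{N-j}\big)^{-k}.
\]
\end{itemize}
In both cases $F$ is increasing in $g_N$, with derivative $L^2\mu_N$. Let $\mu$ be the resulting flow. For a point $p=(\theta_p,e_p)$ of $\Pi_n$, write $\partial_p$ for the derivative in $e_p$. Almost surely on $\Omega$, the layers are simplicial polytopes whose facets persist under small changes of $e_p$. The chain rule gives
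\begin{equation}\label{e.deriv}
\partial_pF=J(\theta_p,g_{n-1}(\theta_p))\,\mu_{n-1}(\{\theta_p\}).
\end{equation}
By Lemmas \ref{l.block} and \ref{l.local}, on $\Omega$ the points of $\Pi_n$ over a unit ball $B_1(y)$ satisfy
\begin{equation}\label{e.cellbound}
\sum_p\partial_pF\le C\M(y,n)R_*(y,n-1)^k,\qquad e_p\le CR_*(y,n-1)^2\ \text{ if }\partial_pF\ne0 .
\end{equation}

\begin{lemma}\label{l.poincare}
Let $\Xi$ be a square integrable function of the noise and of further independent Poisson processes of the same kind. Suppose $\Xi$ is absolutely continuous in the height of each point, and does not depend on a point once it is high enough. Then
\[
\Var(F-\Xi)\le C\,\E\sum_pe_p^2\big(1_\Omega\partial_pF-\partial_p\Xi\big)^2+Ce^{-L^c}.
\]
\end{lemma}

\begin{proof}
The Poincar\'e inequality for Poisson processes \cite[Chapter 18]{LP} bounds the variance by $\E\int(D_p(F-\Xi))^2dp$, where $D_p$ is the effect of adding $p$. This effect is minus the integral of the derivative over heights from $e_p$ to $\infty$.

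Split $\partial F=1_\Omega\partial F+1_{\Omega^c}\partial F$ under this integral. Since $F$ is monotone in the height, the integral of the second term is at most $L^C$. It vanishes if $e_p>CL^2$, because the point then lies in the core. It also vanishes if $\Omega$ holds both with and without $p$, by the last remark of Section \ref{s.control}. By the Mecke formula it contributes at most $Ce^{-L^c}$.

To the rest apply Hardy's inequality $\int_0^\infty(\int_e^\infty q)^2de\le4\int_0^\infty e^2q^2de$ and the Mecke formula.
\end{proof}

By \eqref{e.Rstar} and \eqref{e.cellbound}, a unit cell at a time $n>L^\ep+1$ contributes at most $C\M^2$ to $\E\sum e_p^21_\Omega(\partial_pF)^2$. All earlier times together contribute at most $CL^{(2k+5)\ep}\max_{n\le L^\ep+1}\sum_y\M(y,n)^2$. This is $o(m)$ in case (A) and $o(1)$ in case (B). Therefore
\begin{equation}\label{e.var}
\Var F\le Cm\quad\text{in case (A)},\qquad\Var F\le C\sum_{s=1}^Ns^{-k/2}\quad\text{in case (B)}.
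\end{equation}

\subsection{Comparison with the cell problem}

Fix integers $\tau=r^2$ and $W$. From now on, $o(1)$ denotes a quantity that vanishes when we let $L\to\infty$, then $W\to\infty$, and then $\tau\to\infty$, taking upper limits. It is uniform in $N$.

Cut time into blocks of length $\tau$. Cut the sphere into patches of diameter comparable to $cL^{1/2}$ by radially projecting a subdivision of the boundary of a cube. For each block and patch choose a chart, and keep the cubes of a grid of side $W$ that lie inside the patch. A \emph{box} is such a cube times the block. We keep the boxes that lie between the times $L^\ep+1$ and $N$. In case (B) we also discard those within parabolic distance $\log L$ of $(\bar\theta,N)$.

For a box $b$ with cube $\square$, take the noise in $b$ and extend it outside $\square$ by independent auxiliary noise. Let $v^0$ be the cell model driven by this noise and started at the bottom of the block. Define
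\[
\xi_b=\int_\square\big(v^0_\tau(x)-\tfrac12|x|^2\big)\,dx .
\]
The $\xi_b$ are independent and identically distributed. Their law depends only on $d$, $\tau$ and $W$, and it has all moments by \eqref{e.cell}.

Let $w$ solve the adjoint of \eqref{e.L} backward from time $t_N$. Its terminal value is $\varphi(\theta/G)G^{-d-1}$ in case (A) and $L^{-k}\delta_{\bar\theta}$ in case (B). Let $c_b$ and $\M_b$ be the values of $Jw$ and $\M$ at a point of $b$. Then $0\le c_b\le C\M_b$.

\begin{proposition}\label{p.box}
Uniformly over the boxes $b$,
\[
\E\sum_pe_p^2\big(1_\Omega1_{p\in b}\,\partial_pF-c_b\,\partial_p\xi_b\big)^2=o(1)\,\M_b^2\,\tau W^k ,
\]
where the sum includes the auxiliary points of $b$.
\end{proposition}

\begin{proof}
Work in the chart of $b$, with times $0,\dots,\tau$. The expression $e_p\partial_p$ does not depend on the scaling of heights. Replace $\mu$ by $1_\Omega G_t\mu/\M_b$, and put $\bar c=c_b/\M_b$. Since $J=\omega G_t$, formula \eqref{e.deriv} says that for $p=(y_p,e_p)\in\Pi_i$,
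\[
1_\Omega\,e_p\partial_pF/\M_b=(1+o(1))\,e_p\,\mu_{i-1}(\{y_p\}).
\]
Let $\lambda$ be the flow of $v^0$ started at time $\tau$ from Lebesgue measure on $\square$. Then $\partial_p\xi_b=\lambda_{i-1}(\{y_p\})$. We must compare $\mu$ with $\bar c\lambda$.

Step 1. We collect the consequences of the local law. For a cube $\mathsf q\subseteq\square$ of side $R\ge1$ and each $i$,
\begin{equation}\label{e.weak}
\E\,\mu_i(\mathsf q)^a\le C_aR^{ka}\quad(a\ge1),\qquad\limsup_{L\to\infty}\E\big|\mu_i(\mathsf q)-\bar cR^k\big|\le\delta_RR^k,
\end{equation}
where $\delta_R\to0$ as $R\to\infty$. The first bound follows from Lemma \ref{l.local} and \eqref{e.Rstar}.

For the second, squeeze $1_{\mathsf q}$ between smooth bumps and apply Lemma \ref{l.local}. By duality, $\mu_N(\psi_N)$ is the integral of the bump against $wL^kd\theta$, up to an error that vanishes as $L\to\infty$; in case (A) this uses Lemma \ref{l.global}. Finally, $L^kd\theta$ is asymptotically $\omega\,dx$, and $w/\M_b$ is asymptotically constant on $b$.

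Let $\lambda^\infty\ge\lambda$ be the flow of $v^0$ started from Lebesgue measure on $\R^k$. By monotone convergence it satisfies \eqref{e.weak} with $\bar c=1$, and it satisfies the analogue of \eqref{e.cellbound} with $\M=1$. It is stationary with intensity one. For fixed $\tau$, stationarity and dominated convergence show that walks crossing $\partial\square$ are negligible as $W\to\infty$:
\begin{equation}\label{e.boundary}
\E\lambda_i(\square^c)+\E(\lambda_i^\infty-\lambda_i)(\square)+\E\sum_{y_p\notin\square}(e_p+e_p^2\partial_p\xi_b)\,\partial_p\xi_b=o(W^k).
\end{equation}

Next we discard a small part of $\mu$. Restrict $\mu_\tau$ to the points $x\in\square$ that are at distance at least $r^4$ from $\partial\square$, are $r$-regular at time $\tau$, and satisfy $|v^0_\tau(x)-\frac12|x|^2-\rho\tau|\le r^{3/2}$. Transport this measure by the walk of the gauge model, without weights, and call the result $\mu'_i$.

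These walks stay in $\square$ and their weights are $1+o(1)$, so $\mu'_i\le(1+o(1))\mu_i$. By \eqref{e.weak} and Cauchy--Schwarz, the expected mass of $\mu'_i$ is $(\bar c+o(1))W^k$. So is the expected mass of $\mu_i$ in $\square$. Hence, in total variation,
\begin{equation}\label{e.trunc}
\E\|1_\square\mu_i-\mu_i'\|=o(1)W^k .
\end{equation}

Step 2. Let $\Delta_i(z)$ be the total variation distance between the step distributions of the two models at $(z,i)$. We claim that
\begin{equation}\label{e.same}
\sum_i\E\int\Delta_i\,d\mu_i'=o(1)\,\tau W^k .
\end{equation}
For the walk $Y$ of the gauge model, put
\[
\Gamma_i(z)=\qE\big[v^0_{i-1}(Y_{i-1})+e_i\bigm|Y_i=z\big]-v^0_i(z).
\]
On the support of $\mu'_i$, this step is a competitor for $v^0$, so $\Gamma_i\ge0$. Along a walk from $(x,\tau)$ the expectations of the $\Gamma_i$ telescope to $\frac12|x|^2+\frac12\qE|Z|^2+\mathsf E-v^0_\tau(x)$. By \eqref{e.cost} this is $O(r^{2-\beta})$. Thus
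\begin{equation}\label{e.gap}
\sum_i\E\int\Gamma_i\,d\mu'_i\le C\tau^{1-\beta/2}W^k .
\end{equation}

Let $a_z$ be the affine function of the facet of $v^0_i$ above $z$. The \emph{reduced cost} of $(y,e)\in\Pi_i$ is $v^0_{i-1}(y)+e-a_z(y)\ge0$. Then $\Gamma_i(z)$ is the expected reduced cost of the step. For $i<\tau$, the measure $\mu_i'$ is carried by points of $\Pi_{i+1}$. Given $s$ and $\delta$, call a unit cell \emph{generic} at time $i$ if:
\begin{itemize}
\item it is $s$-regular at times $i$ and $i+1$ in both models;
\item any $k+1$ points of $\Pi_i$ within distance $s$ of the cell, with heights at most $s^2$, project to a simplex of volume at least $\delta$;
\item for each point $(z,e')\in\Pi_{i+1}$ over the cell with $e'\le s^2$, every point of $\Pi_i$ within distance $s$ of the cell that is not a vertex of the facet of $v_i^0$ above $z$ has reduced cost at least $\delta$.
\end{itemize}
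The last condition fails with probability at most $C_s\delta$. Indeed, $\Pi_{i+1}$ is independent of $v_i^0$. Deleting a point that is not a vertex of the facet leaves $a_z$ unchanged, so in the Mecke formula its height is confined to an interval of length $\delta$. It follows that the probability of being non-generic is as small as we like, uniformly in $i$ and $L$, if $s$ is large and then $\delta$ is small.

In a generic cell, the step of $Y$ puts mass at most $\Gamma_i/\delta$ off the vertices of the facet. Both step distributions have mean $z$, and the facet is nondegenerate. Therefore $\Delta_i\le C_s\delta^{-2}\Gamma_i$. Use \eqref{e.gap} on the generic cells. On the other cells use $\Delta_i\le2$, Cauchy--Schwarz and \eqref{e.weak}. This proves \eqref{e.same}.

Step 3. Let $\zeta_i=\mu_i'-\bar c\lambda_i$. We claim that
\begin{equation}\label{e.strong}
\sum_i\E\|\zeta_i\|=o(1)\,\tau W^k .
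\end{equation}
Fix $\delta>0$, and take $R$, $S$, $c_R$ from Lemma \ref{l.merge}. Tile $\R^k$ by cubes $\mathsf q$ of side $R$. Call $\mathsf q$ \emph{merging} at time $i\ge S$ if the conclusion of that lemma holds there for $v^0$. On a merging cube, the $S$-step kernel of $v^0$ has a common atom of mass $c_R$. It therefore reduces the norm of $1_{\mathsf q}\zeta_i$ by at least $c_R(|\zeta_i|(\mathsf q)-|\zeta_i(\mathsf q)|)$. Hence
\[
\|\zeta_{i-S}\|\le\|\zeta_i\|-c_R\sum_{\mathsf q\text{ merging}}\big(|\zeta_i|(\mathsf q)-|\zeta_i(\mathsf q)|\big)+\sum_{i-S<l\le i}\int\Delta_l\,d\mu'_l .
\]
Sum over $i$ and take expectations. Since $\E\|\zeta_i\|\le CW^k$, and by \eqref{e.same},
\[
\sum_i\E\|\zeta_i\|\le\sum_{i\ge S}\E\Big[\sum_{\mathsf q}|\zeta_i(\mathsf q)|+\sum_{\mathsf q\text{ not merging}}|\zeta_i|(\mathsf q)\Big]+\frac{CS}{c_R}\big(1+o(1)\tau\big)W^k .
\]
By \eqref{e.weak}, \eqref{e.boundary}, \eqref{e.trunc} and Cauchy--Schwarz, the first sum is at most $C(\delta_R+\delta^{1/2}+o(1))\tau W^k$. The parameters $\delta$ and $R$ were fixed before $\tau$. Letting $R\to\infty$ and $\delta\to0$ proves \eqref{e.strong}.

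Step 4. For $p\in\Pi_i$ over $\square$, let $d_p$ be the mass of $|\mu_{i-1}-\bar c\lambda_{i-1}|$ at $y_p$. Then
\[
\E\sum e_p^2d_p^2\le\Big(\E\sum d_p\Big)^{1/2}\Big(\E\sum e_p^4d_p^3\Big)^{1/2}.
\]
The first sum is $o(1)\tau W^k$ by \eqref{e.trunc} and \eqref{e.strong}. The second is $O(\tau W^k)$ by \eqref{e.Rstar} and \eqref{e.cellbound}. The auxiliary points are covered by \eqref{e.boundary}.
\end{proof}

Now apply Lemma \ref{l.poincare} with $\Xi=\sum c_b\xi_b$. Different $\xi_b$ depend on different points. The gaps between cubes occupy a vanishing fraction of every ball of radius at least $\log L$. In case (B) with $d=3$, the cells near $(\bar\theta,N)$ contribute $O(\log\log L)$. So the bounds used for \eqref{e.var} show that the cells outside the boxes are negligible, and
\begin{equation}\label{e.main}
\Var\Big(F-\sum_bc_b\xi_b\Big)=
\begin{cases}
o(1)\,m&\text{in case (A)},\\
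o(1)\log m&\text{in case (B) with }d=3.
\end{cases}
\end{equation}
A box occupies $\omega W^kL^{-k}\cdot\rho\tau L^{-2}$ of the measure $d\theta\,dt$. So in case (A), if $t_N\to t$, then as $L\to\infty$,
\begin{equation}\label{e.riemann}
m^{-1}\tau W^k\sum_bc_b^2\ \to\ \alpha\int_0^t\!\!\int_{S^k}JG_tw^2\,d\theta\,ds .
\end{equation}

\subsection{The noise strength}

\begin{lemma}\label{l.sigma}
There is a $\sigma>0$, depending only on $d$, such that $\Var\xi_b=(\sigma^2+o(1))\tau W^k$. Moreover, $\gamma^2:=\frac14(d+1)^2\alpha\sigma^2\ge1$.
\end{lemma}

\begin{proof}
Take the uniform density on a ball and $\varphi=1$, so that the limit in \eqref{e.riemann} is a number $\Theta>0$. By \eqref{e.main},
\[
(m^{-1}\Var F)^{1/2}-\big(\Theta\Var\xi_b/(\tau W^k)\big)^{1/2}=o(1).
\]
The first term depends only on $m$ and is bounded. The second depends only on $\tau$ and $W$. So both converge, which defines $\sigma$.

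For the lower bound we correlate $\xi=\xi_b$ with the compensated number of vertices, a statistic studied in \cite{LM}. For a potential point $p=(y,e)$ of $\Pi_i$, with $i\le\tau$ and $y\in\square$, let $a(p)$ indicate that $e<v^0_i(y)-v^0_{i-1}(y)$. Set $a=0$ for all other $p$. Then $\int a\,dp=\xi$. Let
\[
\mathcal Z=\sum_{p\in\Pi}a(p;\Pi\setminus\{p\})-\int a(p;\Pi)\,dp .
\]
The Mecke formula gives $\E\mathcal Z=0$ and
\[
\E[\xi\mathcal Z]=\E\int a(p)D_p\xi\,dp,\qquad\E\mathcal Z^2=\E\xi+\E\iint D_pa(p')\,D_{p'}a(p)\,dp\,dp' .
\]
The last integrand vanishes almost everywhere. Indeed, a later point cannot affect an earlier layer. Also, two distinct points outside a convex set cannot each lie in the convex hull of that set and the other point.

For $p$ over $\square$, we have $D_p\xi=0$ when $a(p)=0$. Writing $D_p\xi$ as an integral of the derivative and using the Mecke formula again,
\[
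\E[\xi\mathcal Z]=-\E\sum_{y_p\in\square}e_p\partial_p\xi=-W^k\,\E\,\mathsf E+o(W^k).
\]
Here $\mathsf E=\qE\sum e_i$ for the walk from $(0,\tau)$ down to time $0$, and we used \eqref{e.boundary}.

Multiply all heights by $s$. By scaling, this multiplies $\E v^0_\tau(0)$ by $s^{2/(d+1)}$. By \eqref{e.control} for competitors, it changes $v^0_\tau(0)$ by at most $(s-1)\mathsf E$. Hence $\E\,\mathsf E=\frac2{d+1}\E v^0_\tau(0)$. Finally $\E\xi=W^k\E v_\tau^0(0)=(\rho+o(1))\tau W^k$. Cauchy--Schwarz gives $\sigma^2\ge4\rho/(d+1)^2$.
\end{proof}

\subsection{Scaling limit}

By Lemma \ref{l.global}, the gauge model agrees with the peeling of $X_m$ up to layer $\alpha L^2T$ on $\Omega$. Our statistics have polynomially bounded moments, so $\Omega^c$ affects neither their limits nor their means and variances.

\begin{proof}[Proof of Theorem \ref{t.main}]
Write $\varphi$ as a difference of nonnegative smooth functions. Then \eqref{e.main} extends to all $\varphi$ by linearity. For fixed $\tau$ and $W$, the sum $m^{-1/2}\sum c_b(\xi_b-\E\xi_b)$ has independent identically distributed terms with bounded weights. By \eqref{e.riemann} it is asymptotically normal. With \eqref{e.main} and Lemma \ref{l.sigma}, we conclude that the statistic in (2) is asymptotically normal with variance
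\begin{equation}\label{e.limitvar}
\sigma^2\alpha\int_0^t\!\!\int_{S^k}JG_tw^2\,d\theta\,ds ,
\end{equation}
and that its variance converges to this number.

We identify \eqref{e.limitvar}. Perturb $f$ by $\dot f$. By \eqref{e.G}, the first variation $P$ of $G$ solves
\[
P_t=\mathcal LP-\tfrac2{d+1}G_t\dot f/f,\qquad P(\cdot,0)=0,
\]
and $\RR\dot f=-P/G_t$. In the coordinates $x=\theta/G(\theta,s)$ we have $f\,dx=(G_t/J)\,d\theta\,ds$. So the first variation of $\int_{\{h>t\}}\varphi\,dx$ is
\[
-\int_{S^k}w(t)P(t)\,d\theta=\frac2{d+1}\int_0^t\!\!\int_{S^k}wG_t\frac{\dot f}f\,d\theta\,ds=\frac2{d+1}\int_{\{h<t\}}Jw\dot f\,dx .
\]
Thus $q=\frac2{d+1}Jw$ on $\{h<t\}$ and $q=0$ elsewhere. Hence \eqref{e.limitvar} equals $\gamma^2\int fq^2dx$. This proves (2).

For (1), note that on $\Omega$,
\[
L^{-2}\int\varphi\,h_{X_m}dx=L^{-2}\sum_{N\le\alpha L^2T}\int_{K_N}\varphi\,dx,
\]
since later peels miss the support of $\varphi$. The bound \eqref{e.main} is uniform in $N$, and the variables $\xi_b$ do not depend on $N$. By the triangle inequality in $L^2$, we may average \eqref{e.main} over $N$. This replaces $q=q_t$ by $\alpha\int_0^Tq_t\,dt$, which is $\alpha\RR^*\varphi$ by the coarea formula. The argument above then proves (1).
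\end{proof}

\begin{proof}[Proof of Theorem \ref{t.point}]
Let $\bar\theta=x/|x|$ and $F_N=L^2g_N(\bar\theta)/G_t(\bar\theta,h(x))$. Let $y$ be the value of $F_N$ when $g_N(\bar\theta)=1/|x|$. On $\Omega$, we have $h_{X_m}(x)\ge N$ if and only if $F_N<y$. Let $N_*$ be the first $N$ with $\E F_N\ge y$. By Lemma \ref{l.global}, $t_{N_*}\to h(x)$.

Let $1\le s\le L^{1/2}$, and let $N$ be within $L^{1/2}$ of $N_*$. Apply Proposition \ref{p.flat} at the smallest integer scale $r\ge\sqrt s$ at which $(\bar\theta,N+s)$ is flat. This gives
\[
\E[F_{N+s}-F_N]=\rho s+O(s^{1-\beta/2})+\delta_Ls,\qquad\delta_L\to0 .
\]
So for integers $s$ with $|s|\le L^{1/2}$, the event $h_{X_m}(x)\ge N_*+s$ coincides on $\Omega$ with
\begin{equation}\label{e.convert}
F_{N_*+s}-\E F_{N_*+s}<-\rho s+O\big(1+|s|^{1-\beta/2}+|\delta_Ls|\big).
\end{equation}

If $d\ge4$, then $\Var F_N\le C$ by \eqref{e.var}. Chebyshev's inequality shows that $h_{X_m}(x)-N_*$ is tight, and so $N_m-N_*$ is bounded.

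Let $d=3$. At $s$ layers before $N$, with $1\ll s\ll L^2$, the weight $c_b/G_t(\bar\theta,h(x))$ is asymptotic to the heat kernel on $\R^2$ with covariance $2\nu sI$, in the chart at $(\bar\theta,N)$. The square of this kernel has integral $1/(8\pi\nu s)$. Times with $s\ge\delta L^2$ contribute $O(\log(1/\delta))$. Since $L^2=m^{1/2}$,
\[
\tau W^2\sum_b\frac{c_b^2}{G_t(\bar\theta,h(x))^2}\sim\frac{\log m}{16\pi\nu}.
\]
The weights are bounded, so Lindeberg's theorem applies to $\sum c_b\xi_b$. By \eqref{e.main} and Lemma \ref{l.sigma}, $(F_N-\E F_N)/\sqrt{\log m}$ is asymptotically normal with variance $\sigma^2/(16\pi\nu)=\gamma^2/(16\pi)$. Taking $s$ proportional to $\sqrt{\log m}$ in \eqref{e.convert} gives the theorem with $N_*$ in place of $N_m$. It follows that $N_m-N_*=o(\sqrt{\log m})$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aldous} D. Aldous, \emph{The $\zeta(2)$ limit in the random assignment problem}, Random Structures Algorithms 18 (2001).

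\bibitem{Andrews} B. Andrews, \emph{Contraction of convex hypersurfaces by their affine normal}, J. Differential Geom. 43 (1996).

\bibitem{AFL} S. Armstrong, B. Fehrman and J. Lin, \emph{Green function and invariant measure estimates for nondivergence form elliptic homogenization}, arXiv:2211.13279.

\bibitem{Barnett} V. Barnett, \emph{The ordering of multivariate data}, J. Roy. Statist. Soc. Ser. A 139 (1976).

\bibitem{BD} N. Berger and J.-D. Deuschel, \emph{A quenched invariance principle for non-elliptic random walk in i.i.d.\ balanced random environment}, Probab. Theory Related Fields 158 (2014).

\bibitem{BK} R. Burton and M. Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. 121 (1989).

\bibitem{CS} J. Calder and C. K. Smart, \emph{The limit shape of convex hull peeling}, Duke Math. J. 169 (2020); arXiv:1805.08278.

\bibitem{CQ1} P. Calka and G. Quilan, \emph{Limit theory for the first layers of the random convex hull peeling in the unit ball}, arXiv:2206.09631.

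\bibitem{CQ2} P. Calka and G. Quilan, \emph{Limit theory for the first layers of the random convex hull peeling in a simple polytope}, arXiv:2410.05868.

\bibitem{Dalal} K. Dalal, \emph{Counting the onion}, Random Structures Algorithms 24 (2004).

\bibitem{Evans} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).

\bibitem{Friedman} A. Friedman, \emph{Partial Differential Equations of Parabolic Type}, Prentice-Hall, 1964.

\bibitem{GO} A. Gloria and F. Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations}, Ann. Probab. 39 (2011).

\bibitem{GM} Y. Gu and J.-C. Mourrat, \emph{Scaling limit of fluctuations in stochastic homogenization}, arXiv:1503.00578.

\bibitem{LM} G. Last and I. Molchanov, \emph{Poisson hulls}, arXiv:2212.02150.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

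\bibitem{MS} A. Marynych and M. Sadok, \emph{Peelings and wrappings of families of convex sets with applications to strongly convex sets generated by random samples}, arXiv:2606.30617.

\bibitem{Oberman} A. Oberman, \emph{The convex envelope is the solution of a nonlinear obstacle problem}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\end{thebibliography}

\end{document}
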